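\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fg}{\mathfrak{g}}
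\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\cess}{\mathrm{C}^*_{\mathrm{ess}}}
\newcommand{\fb}{\partial_F}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Reduced crossed products by Lie groups]{Simplicity of reduced crossed products by Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Lie group with countably many connected components acting minimally on a locally compact space $X$. We prove that $\rC_0(X) \times_\lambda G$ is simple precisely when some stabilizer subgroup is C*-simple, and that a generic stabilizer subgroup is then C*-simple. For flows of zero-dimensional groups, this is a theorem of Bray-Kennedy. We deduce the result from a characterization of the ideal intersection property for actions that need not be minimal, and we prove a corresponding characterization for \'etale groupoids that need be neither minimal nor Hausdorff. As an application, a flow of a connected center-free semisimple Lie group without compact factors has a simple reduced crossed product exactly when it is minimal and locally free. An example shows that ``generic'' cannot be improved to ``every'', even for open stabilizers.
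\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group and let $X$ be a $G$-space, by which we mean a non-empty locally compact Hausdorff space with a continuous action of $G$. A compact $G$-space is called a $G$-flow. Each invariant open subset $U \subseteq X$ determines an ideal $\rC_0(U) \times_\lambda G$ of the reduced crossed product $\rC_0(X) \times_\lambda G$, so this C*-algebra can only be simple when $X$ is minimal. The problem of deciding which minimal actions do produce simple C*-algebras goes back to Effros-Hahn \cite{EH1967}. When $X$ is a point, it asks whether $G$ is {\em C*-simple}, i.e. whether the reduced C*-algebra $\ca_\lambda(G)$ is simple.

For discrete groups, the problem is now well understood. Topological freeness is sufficient \cite{Ell1980}, and it is necessary if the group is amenable \cite{KT1990,AS1994}. Beyond the amenable case, the first C*-simple group was found by Powers \cite{Pow1975}, and C*-simplicity was characterized by Kalantar-Kennedy \cite{KK2017} and Kennedy \cite{Ken2020}. Kawabe \cite{Kaw2017} extended these characterizations to crossed products, and Kennedy-Kim-Li-Raum-Ursu \cite{KKLRU2021} extended them to \'etale groupoids. Their criteria concern the closures of families of amenable subgroups of the stabilizers.

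Ozawa \cite{Oza2014} found a criterion involving only one stabilizer: a minimal flow of a discrete group has a simple reduced crossed product as soon as some $G_x$ is C*-simple. He asked about the converse. After partial results of Hartman-Kalantar \cite{HK2026}, Bray-Kennedy \cite{BK2026} and, independently, Boldrini proved the converse for countable groups, and showed that a generic stabilizer is then C*-simple.

Boldrini \cite{Bol2026}, using work of Christensen-Neshveyev \cite{CN2022,CN2024}, subsequently proved that a second countable minimal Hausdorff \'etale groupoid with compact unit space has a simple reduced C*-algebra if and only if a generic isotropy group is C*-simple. He leaves open whether one C*-simple isotropy group is enough in that setting.

Much less is known about non-discrete groups. Free minimal actions of amenable groups have simple crossed products in the second countable setting, by work of Gootman-Rosenberg \cite{GR1979}, and Raum \cite{Rau2019} proved that C*-simple groups are totally disconnected. However, Ozawa's criterion makes sense for any locally compact group.

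\begin{question*}
Let $G$ be a locally compact group and let $X$ be a minimal $G$-space. Is the simplicity of $\rC_0(X) \times_\lambda G$ equivalent to the existence of a C*-simple stabilizer subgroup?
\end{question*}

We will answer this question for Lie groups. Throughout, a {\em Lie group} is a real Lie group with countably many connected components. In particular, the zero-dimensional Lie groups are the countable discrete groups. No smoothness or metrizability is required of $X$. The next result is proved in Section~\ref{sec:slices}.

\begin{thmintro} \label{thmintro:main}
Let $G$ be a Lie group and let $X$ be a minimal $G$-space. The following are equivalent:
\begin{enumerate}
\item The C*-algebra $\rC_0(X) \times_\lambda G$ is simple;
\item Some stabilizer subgroup $G_x$ is C*-simple;
\item The set $\{x \in X : G_x \text{ is C*-simple}\}$ is comeager in $X$.
\end{enumerate}
\end{thmintro}

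For $\dim G = 0$ and compact $X$, this is the main theorem of \cite{BK2026}. The example given there of $\mathrm{PSL}_2(\bR)$ with the discrete topology shows that the restriction on the number of components is needed. We do not settle the question for general totally disconnected groups.

Minimality can also be removed. We will say that $X$ has the {\em intersection property} if every non-zero ideal of $\rC_0(X) \times_\lambda G$ contains $\rC_0(U) \times_\lambda G$ for some non-empty invariant open subset $U \subseteq X$. For discrete $G$, this is the usual requirement that every non-zero ideal has non-zero intersection with $\rC_0(X)$.

\begin{thmintro} \label{thmintro:intersection}
Let $G$ be a Lie group and let $X$ be a $G$-space. The following are equivalent:
\begin{enumerate}
\item $X$ has the intersection property;
\item The set $\{x \in X : G_x \text{ is C*-simple}\}$ is dense in $X$;
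\item The set $\{x \in X : G_x \text{ is C*-simple}\}$ is comeager in $X$.
\end{enumerate}
\end{thmintro}

One ingredient is the following extension of Boldrini's theorem, which dispenses with minimality, the Hausdorff condition, and the compactness and metrizability of the unit space. Here $\cess(\G)$ is the essential C*-algebra of Kwa\'sniewski-Meyer \cite{KM2021}, which is the reduced C*-algebra when $\G$ is Hausdorff.

\begin{thmintro} \label{thmintro:groupoid}
Let $\G$ be an \'etale groupoid with locally compact Hausdorff unit space $T$, and suppose that $\G$ is covered by countably many open bisections. The following are equivalent:
\begin{enumerate}
\item Every non-zero ideal of $\cess(\G)$ has non-zero intersection with $\rC_0(T)$;
\item The set $\{t \in T : \G_t^t \text{ is C*-simple}\}$ is comeager in $T$.
\end{enumerate}
\end{thmintro}

Breuillard-Kalantar-Kennedy-Ozawa \cite[Theorem 7.1]{BKKO2017} proved that every minimal flow of a discrete C*-simple group has a simple reduced crossed product. Although a non-trivial connected group is never C*-simple, Theorem~\ref{thmintro:main} yields a counterpart for semisimple groups.

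\begin{corintro} \label{corintro:semisimple}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors, and let $X$ be a $G$-flow. Then $\rC(X) \times_\lambda G$ is simple if and only if $X$ is minimal and every stabilizer subgroup is discrete.
\end{corintro}

A version of Ozawa's question recorded by Gardella \cite[Problem 6.2.1]{Gar2026} asks whether simplicity forces {\em every} open stabilizer to be C*-simple. Example~\ref{exam:toeplitz} gives a negative answer for a finitely generated group.

The strategy of combining Baire category with the stabilizers of the Furstenberg boundary is taken from \cite{BK2026}, and the use of analytic sets is taken from \cite{Bol2026}. We apply these ideas to operator norms instead of confined subgroups. The implication (2) $\Rightarrow$ (1) in Theorem~\ref{thmintro:groupoid} follows the method of \cite{CN2024}.

The remainder of the paper has four sections. In Section~\ref{sec:norms}, we attach to each countable group a seminorm that detects the failure of C*-simplicity. In Section~\ref{sec:groupoids}, we use it to prove Theorem~\ref{thmintro:groupoid}. In Section~\ref{sec:dimension}, we use differential operators to construct ideals from stabilizers of positive dimension. In Section~\ref{sec:slices}, we pass to \'etale groupoids near points with discrete stabilizer, and show that for these particular groupoids a dense set of C*-simple isotropy groups is automatically comeager. We then prove the main results and give the example.

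\subsection*{AI use statement}

This manuscript was written by an AI system.

\section{Amenable subgroups and quasi-regular representations} \label{sec:norms}

For a second countable locally compact group $H$, let $\Sub(H)$ denote the compact metrizable space of closed subgroups with the Chabauty topology. A {\em uniformly recurrent subgroup} (URS) is a minimal non-empty closed conjugation-invariant subset of $\Sub(H)$.

In this section, $H$ is countable and discrete. For $K \leq H$, let $\lambda_{H/K}$ be the quasi-regular representation on $\ell^2(H/K)$. It extends to $\ca_\lambda(H)$ if $K$ is amenable. Let $1_K$ be the functional on $\bC H$ that sums the coefficients over $K$. Then
\begin{equation} \label{eq:norm}
\|\lambda_{H/K}(a)\|^2 = \sup_b \frac{1_K(b^*a^*ab)}{1_K(b^*b)}, \qquad a \in \bC H,
\end{equation}
where $b$ ranges over the elements of $\bQ(i)H$ with $1_K(b^*b) > 0$. Hence $\|\lambda_{H/K}(a)\|$ is a lower semicontinuous conjugation-invariant function of $K$.

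Let $\fb H$ be the Furstenberg boundary and let $\A_H = \{H_z : z \in \fb H\}$. We will need three facts. The first two are from \cite{KK2017,BKKO2017}, and the third is from \cite[Propositions 2.14 and 2.21, Theorem 2.16]{LBMB2018}.
\begin{enumerate}
\item[(F1)] The algebra $\rC(\fb H)$ is injective for $H$-equivariant unital completely positive maps, and the identity is the only such map from $\rC(\fb H)$ to itself.
\item[(F2)] Every element of $H$ has a clopen set of fixed points in $\fb H$, and $H$ is C*-simple if and only if it acts freely on $\fb H$.
\item[(F3)] The set $\A_H$ is a URS of amenable subgroups. If $\U$ is any URS of amenable subgroups, then each member of $\A_H$ contains a member of $\U$.
\end{enumerate}
Note that an isomorphism $H \to H'$ carries $\A_H$ onto $\A_{H'}$.

\begin{defn}
For $a \in \bC H$, let
\[
m_H(a) = \inf \{ \|\lambda_{H/K}(a)\| : K \leq H \text{ is amenable} \}.
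\]
\end{defn}

\begin{lem} \label{lem:attained}
For every $L \in \A_H$ and $a \in \bC H$, $m_H(a) = \|\lambda_{H/L}(a)\|$.
\end{lem}

\begin{proof}
Let $K \leq H$ be amenable. The orbit closure of $K$ consists of amenable subgroups and contains a URS, so by (F3) it contains a subgroup $K' \leq L$. Since $L$ is amenable, its trivial representation is weakly contained in $\lambda_{L/K'}$. Inducing to $H$ and then using lower semicontinuity gives
\[
\|\lambda_{H/L}(a)\| \leq \|\lambda_{H/K'}(a)\| \leq \|\lambda_{H/K}(a)\|.
\]
As $L$ is itself amenable, the result follows.
\end{proof}

The next lemma is a form of the rigidity argument in \cite{KK2017,BKKO2017}.

\begin{lem} \label{lem:gap}
If $H$ is not C*-simple, then there is $a \in \bQ(i)H$ with $m_H(a) < 1$ and $\|\lambda_H(a)\| > 2$.
\end{lem}

\begin{proof}
Fix $z \in \fb H$ and let $L = H_z$. It suffices to show that $\lambda_{H/L}$ is not faithful on $\ca_\lambda(H)$. Indeed, we can then approximate an element of norm $3$ in its kernel and apply Lemma~\ref{lem:attained}.

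Suppose that it is faithful. By (F1), the canonical trace extends to an equivariant unital completely positive map $\Phi : \mathrm{B}(\ell^2(H/L)) \to \rC(\fb H)$, so that $\Phi(\lambda_{H/L}(s)) = 0$ for $s \neq e$. Represent $\rC(\fb H)$ by $\pi(f)\delta_{hL} = f(hz)\delta_{hL}$. By (F1), $\Phi \circ \pi$ is the identity, so the range of $\pi$ lies in the multiplicative domain of $\Phi$.

By (F2), some $s \neq e$ has a non-empty clopen set of fixed points. Let $p$ be its indicator function. If $s$ fixes $hz$, then $shL = hL$, so $\lambda_{H/L}(s)\pi(p) = \pi(p)$. Applying $\Phi$ gives $0 = p$, a contradiction.
\end{proof}

\section{Isotropy groups of \'etale groupoids} \label{sec:groupoids}

Let $\G$ and $T$ be as in Theorem~\ref{thmintro:groupoid}, and fix a cover $(B_n)_{n \in \bN}$ of $\G$ by open bisections. Write $s$ and $r$ for the source and range maps, $\G_t = s^{-1}(t)$ and $\G_t^y = \G_t \cap r^{-1}(y)$. For an open bisection $B$ and $t \in s(B)$, let $B(t)$ be the element of $B$ with source $t$. Let $\mathcal{C}(\G)$ be the convolution algebra spanned by the spaces $\rC_c(B)$, with functions extended by zero, and let $\lambda_t$ be its regular representation on $\ell^2(\G_t)$.

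We will call a unit $t$ {\em safe} if, for all open bisections $B$ and $B'$ defined at $t$, $B(t) \neq B'(t)$ implies that $B(y) \neq B'(y)$ for all $y$ near $t$. The set $T_s$ of safe units is invariant. It is comeager, since every other unit lies in the boundary of one of the open sets $s(B_m \cap B_n)$, and it equals $T$ if $\G$ is Hausdorff. In the terminology of \cite[Section 7]{KM2021}, these are the units that are not dangerous, and $\cess(\G)$ is the separated completion of $\mathcal{C}(\G)$ in the seminorm
\[
\|b\| = \sup_{t \in T_s} \|\lambda_t(b)\|.
\]
For $b \in \mathcal{C}(\G)$, the function $t \mapsto \langle \lambda_t(b)\delta_t, \delta_t \rangle = b(t)$ is continuous on $T_s$. Taking uniform limits, $t \mapsto \langle \lambda_t(b)\delta_t, \delta_t \rangle$ is continuous on $T_s$ for all $b \in \cess(\G)$.

For a subgroup $K \leq \G_t^t$, let $\pi_K$ be the representation of $\mathcal{C}(\G)$ on $\ell^2(\G_t/K)$ by left convolution. The vector $\delta_K$ is cyclic, with vector functional $\phi_K(b) = \sum_{k \in K} b(k)$. If $K$ is amenable, then $\phi_K$ is the pointwise limit of the vector functionals of $\lambda_t$ at the normalized indicator functions of a F{\o}lner sequence. Hence $\pi_K$ extends to $\cess(\G)$ whenever $K$ is amenable and $t$ is safe.

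Let $\I$ be the interior of the isotropy of $\G$, with fibers $\I_t \leq \G_t^t$, and let
\[
T_0 = \{t \in T_s : \I_t = \G_t^t\}.
\]
This set is invariant. It is also comeager, because $\{t : r(B_n(t)) = t\}$ is relatively closed in $s(B_n)$, so its non-interior points form a nowhere dense set.

Put $C_n = B_n \cap \I$. For a finitely supported function $w : \bN \to \bC$, let $D_w$ be the intersection of the open sets $s(C_n)$ with $w(n) \neq 0$. For $t \in D_w$, let
\[
w_t = \sum_n w(n) C_n(t) \in \bC \I_t, \qquad N_w(t) = \|\lambda_{\I_t}(w_t)\|, \qquad M_w(t) = m_{\I_t}(w_t).
\]
We will say that $w$ is {\em rational} if it takes values in $\bQ(i)$. For $f \in \rC_c(D_w)$, let
\[
f \cdot w = \sum_n w(n) (f \circ s) 1_{C_n} \in \mathcal{C}(\G).
\]
This element is supported in $\I$, so it acts on each summand $\ell^2(\G_t^y)$ of $\ell^2(\G_t)$ as $f(y) w_y$. Since $\I_y$ acts freely on $\G_t^y$, we obtain
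\begin{equation} \label{eq:regular}
\|f \cdot w\| = \sup_{y \in T_s \cap D_w} |f(y)| N_w(y).
\end{equation}
Similarly, let $t \in T_0$ and $K \in \A_{\I_t}$. For $\gamma \in \G_t^y$, the $\I_y$-set $\G_t^y/K$ is isomorphic to $\I_y / \gamma K \gamma^{-1}$, and $\gamma K \gamma^{-1} \in \A_{\I_y}$. Hence Lemma~\ref{lem:attained} gives
\begin{equation} \label{eq:quasi-regular}
\|\pi_K(f \cdot w)\| = \sup_{y \in r(\G_t) \cap D_w} |f(y)| M_w(y),
\end{equation}
with the empty supremum read as zero.

\begin{lem} \label{lem:regularity}
The function $N_w$ is lower semicontinuous at every safe unit in $D_w$. The set $\{t \in D_w : M_w(t) < 1\}$ has the Baire property.
\end{lem}

\begin{proof}
Apply \eqref{eq:norm} with $K$ trivial and $b = v_t$. The resulting quotient depends only on which of finitely many words in the elements $C_n(t)$ are units. If $t$ is safe, this does not change when $t$ is replaced by a nearby unit. This proves the first statement.

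For the second, let $\bF$ be the free group on $(c_n)_{n \in \bN}$. Let $P_t \leq \bF$ be generated by the $c_n$ with $t \in s(C_n)$, and let $Q_t$ be the kernel of the surjection $P_t \to \I_t$ sending $c_n$ to $C_n(t)$. For $u \in \bF$, the sets $\{t : u \in P_t\}$ and $\{t : u \in Q_t\}$ are open. So $t \mapsto (P_t, Q_t)$ is a Borel map from $T$ to $\Sub(\bF)^2$.

Let $a = \sum_n w(n) c_n$. Consider the triples $(P,Q,K) \in \Sub(\bF)^3$ such that $Q \trianglelefteq P$, $Q \leq K \leq P$, $K/Q$ is amenable, $a \in \bC P$ and $\|\lambda_{P/K}(a)\| < 1$. By F{\o}lner's criterion and \eqref{eq:norm}, they form a Borel set. Its projection to the first two coordinates is analytic, and the preimage of this projection in $T$ is the set in question. That set is therefore obtained from Borel sets by the Souslin operation, which preserves the Baire property in any topological space \cite[Corollary 29.14]{Kec1995}.
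\end{proof}

\begin{prop} \label{prop:obstruction}
Suppose that the set of units with non-C*-simple isotropy group is not meager. Then there are a comeager set $\Omega \subseteq T_0$, amenable subgroups $K_t \leq \G_t^t$ for $t \in \Omega$, an element $a = f \cdot w$ and a non-empty open set $Y \subseteq D_w$ such that
\begin{enumerate}
\item $\|\pi_{K_t}(a)\| \leq 1$ for all $t \in \Omega$;
\item $f(y) = 1$ and $N_w(y) > 2$ for all $y \in Y$.
\end{enumerate}
\end{prop}

\begin{proof}
There are only countably many rational $w$. So by Lemma~\ref{lem:gap}, there is one for which the set
\[
\{t \in T_0 \cap D_w : M_w(t) < 1 \text{ and } N_w(t) > 2\}
\]
is not meager. By Lemma~\ref{lem:regularity}, this set lies in the interior of $\{N_w > 2\}$, and there is a non-empty open set $O \subseteq \{N_w > 2\}$ such that $Z = O \setminus \{M_w < 1\}$ is meager.

The saturation $r(s^{-1}(Z))$ is the union of the images of $Z$ under the partial homeomorphisms given by the $B_n$, so it is meager too. Let $\Omega = T_0 \setminus r(s^{-1}(Z))$, and choose $K_t \in \A_{\I_t}$ for each $t \in \Omega$. Choose $f \in \rC_c(O)$ with $0 \leq f \leq 1$ that equals $1$ on a non-empty open set $Y$. Then (2) holds. The orbit of a point of $\Omega$ misses $Z$, so (1) follows from \eqref{eq:quasi-regular}.
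\end{proof}

For rational $w$ and $q \in \bQ$, let $O_{w,q}$ be the interior of $\{N_w > q\}$. Let $T_1$ be the comeager set obtained by removing the boundaries of all the $O_{w,q}$ from $T_0$. If $t \in T_1 \cap D_w$ and $q > N_w(t)$, then a neighborhood of $t$ misses $O_{w,q}$, while Lemma~\ref{lem:regularity} shows that $O_{w,q}$ contains every safe unit with $N_w > q$. Hence
\begin{equation} \label{eq:usc}
\limsup_{T_s \ni y \to t} N_w(y) \leq N_w(t), \qquad t \in T_1 \cap D_w.
\end{equation}
Approximating the coefficients shows that \eqref{eq:usc} holds for all $w$.

For safe $t$, compressing $\lambda_t$ to $\ell^2(\G_t^t)$ gives a contraction $E_t : \cess(\G) \to \ca_\lambda(\G_t^t)$ that extends the restriction of functions. Let $\mathcal{F}_t$ be the set of $f \in \rC_c(T)$ with $0 \leq f \leq 1$ and $f(t) = 1$. The next lemma is a variant of \cite[Theorem 5.1]{CN2024} for the essential C*-algebra.

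\begin{lem} \label{lem:exotic}
For $t \in T_1$ and $b \in \cess(\G)$, $\|E_t(b)\| = \inf_{f \in \mathcal{F}_t} \|fbf\|$.
\end{lem}

\begin{proof}
Denote the infimum by $\rho(b)$. Since $\mathcal{F}_t$ is closed under products, $\rho$ is a seminorm. Since $E_t(fbf) = E_t(b)$, we have $\|E_t(b)\| \leq \rho(b) \leq \|b\|$. It therefore suffices to prove that $\rho(b) \leq \|E_t(b)\|$ for $b \in \mathcal{C}(\G)$.

First let $b \in \rC_c(B)$ for an open bisection $B$. If $B$ misses $\G_t^t$, then the image of the support of $b$ under $(r,s)$ is a compact set missing $(t,t)$, so $\rho(b) = 0$. Otherwise, $B(t) = C_n(t)$ for some $n$, because $t \in T_0$. Then $B$ and $C_n$ agree near $t$, and the continuity of $b$ on $B$ gives $\rho(b - b(B(t))\, g \cdot \delta_n) = 0$ for every $g \in \mathcal{F}_t \cap \rC_c(s(C_n))$.

By linearity, for each $b \in \mathcal{C}(\G)$ there are $w$ and $g \in \mathcal{F}_t \cap \rC_c(D_w)$ such that $w_t = b|_{\G_t^t}$ and $\rho(b - g \cdot w) = 0$. By \eqref{eq:regular} and \eqref{eq:usc},
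\[
\rho(b) = \rho(g \cdot w) \leq N_w(t) = \|E_t(b)\|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:groupoid}]
Suppose that (2) fails, and apply Proposition~\ref{prop:obstruction}. The representation $\pi = \bigoplus_{t \in \Omega} \pi_{K_t}$ of $\cess(\G)$ is faithful on $\rC_0(T)$ because $\Omega$ is dense. We have $\|\pi(a)\| \leq 1$, whereas $\|a\| > 2$ by \eqref{eq:regular}. So $\ker \pi$ is a non-zero ideal, and (1) fails.

Now suppose that (2) holds, and let $J$ be an ideal with $J \cap \rC_0(T) = 0$. Fix $t \in T_1$ with $\G_t^t$ C*-simple. For $\gamma \in \G_t^t$, choose a function $u$ on an open bisection through $\gamma$, continuous and compactly supported there, with $u(\gamma) = 1$. Then $E_t(ub) = \lambda(\gamma)E_t(b)$ and $E_t(bu) = E_t(b)\lambda(\gamma)$. Hence the closure of $E_t(J)$ is an ideal of $\ca_\lambda(\G_t^t)$.

If this ideal is non-zero, then there is $b \in J$ with $\|E_t(b) - 1\| < 1$. Fix $g \in \mathcal{F}_t$. By Lemma~\ref{lem:exotic}, $\|f(b-g)f\| < 1$ for some $f \in \mathcal{F}_t$. So $fgf$ has norm less than $1$ modulo $J$. This is impossible, since the quotient map is isometric on $\rC_0(T)$. Therefore $E_t(J) = 0$.

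It follows that for $b \in J$, the continuous function $t \mapsto \langle \lambda_t(b^*b)\delta_t, \delta_t \rangle$ vanishes on a dense subset of $T_s$, and hence on $T_s$. Thus $\lambda_t(J)\delta_t = 0$ for all $t \in T_s$. Since $\delta_t$ is cyclic and $J$ is an ideal, $J = 0$.
\end{proof}

\section{Stabilizers of positive dimension} \label{sec:dimension}

From now on, $G$ is a Lie group with Lie algebra $\fg$, left Haar measure $dg$ and modular function $\Delta$, and $X$ is a $G$-space. We abbreviate $\rC_0(X) \times_\lambda G$ to $\fA_X$. This is the completion of $\rC_c(G \times X)$ in the norm $\sup_{x \in X} \|\Lambda_x(k)\|$, where
\[
(\Lambda_x(k)\xi)(g) = \int_G k(h,gx)\, \xi(h^{-1}g)\, dh, \qquad \xi \in L^2(G).
\]
Points in the same orbit give unitarily equivalent representations. For an invariant open set $U$, the restriction of $\Lambda_x$ to the ideal $\fA_U$ is non-degenerate if $x \in U$ and is zero otherwise.

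\begin{lem} \label{lem:local}
Let $(U_i)$ be a family of non-empty invariant open subsets of $X$. If $X$ has the intersection property, then so does each $U_i$. The converse holds if $\bigcup_i U_i$ is dense.
\end{lem}

\begin{proof}
The first statement holds because ideals of $\fA_{U_i}$ are ideals of $\fA_X$, and $\fA_U \subseteq \fA_{U_i}$ forces $U \subseteq U_i$. For the second, it suffices to show that an ideal $J$ with $J \cap \fA_{U_i} = 0$ for all $i$ is zero. By non-degeneracy, $\Lambda_x(J) = 0$ for all $x \in \bigcup_i U_i$. Since $x \mapsto \Lambda_x(b)$ is strongly continuous for each $b \in \fA_X$, the same holds for all $x \in X$.
\end{proof}

Let $\fg_x$ be the Lie algebra of $G_x$, so that $\fg_{gx} = \Ad(g)\fg_x$. The set
\[
\{(x,\eta) : \eta \in \fg_x\} = \{(x,\eta) : \exp(\tau\eta)x = x \text{ for all } \tau \in \bR\}
\]
is closed in $X \times \fg$. Since Grassmannians are compact, $\dim \fg_x$ is upper semicontinuous, and $x \mapsto \fg_x$ is continuous on every set where the dimension is constant. In particular,
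\[
X_d = \{x \in X : G_x \text{ is discrete}\}
\]
is open and invariant.

\begin{prop} \label{prop:dimension}
If $X$ has the intersection property, then $X_d$ is dense in $X$.
\end{prop}

\begin{proof}
Suppose not. Inside $X \setminus \overline{X_d}$, the points where $\dim \fg_x$ takes its least value $d \geq 1$ form an invariant open set. On this set, $\fg_x$ locally has a continuous basis, so its Killing form varies continuously. Let $\fk_x$ be the kernel of the Killing form of $\fg_x$. By Cartan's criteria, $\fk_x$ is a solvable ideal, and it is zero exactly when $\fg_x$ is semisimple. Restricting further to the points where $\dim \fk_x$ is least, we obtain a non-empty invariant open set $U$ on which $\fg_x$ and $\fk_x$ are both continuous. By Lemma~\ref{lem:local}, it suffices to show that $U$ does not have the intersection property.

For $x \in U$, let $L_x$ be the identity component of $G_x$. Below we will choose a unitary representation $\sigma_x$ of $L_x$ that is weakly contained in the regular representation. Let $\Pi_x$ be the corresponding induced representation of the crossed product. It acts on the completion of the space of continuous vector-valued functions $\zeta$ on $G$, compactly supported modulo $L_x$, that satisfy
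\begin{equation} \label{eq:equivariance}
\zeta(gl) = \det(\Ad_{\fg/\fg_x}(l))^{1/2}\, \sigma_x(l)^{-1} \zeta(g), \qquad l \in L_x,
\end{equation}
and it is given by the same formula as $\Lambda_x$. Induction preserves weak containment and takes the regular representation of $L_x$ to $\Lambda_x$ (see \cite[Chapter 5]{Wil2007}). So $\Pi_x$ is a representation of $\fA_U$. It is non-zero on $\fA_{U'}$ whenever $x \in U'$. It therefore suffices to find a non-zero element of $\bigcap_{x \in U} \ker \Pi_x$.

Let the complex enveloping algebra $\mathrm{U}(\fg)$ act on smooth functions on $G$ by the derivative $d\lambda$ of left translation. We will also choose a non-zero continuous compactly supported map $u$ from $U$ into a finite-dimensional subspace of $\mathrm{U}(\fg)$. Since $d\lambda$ is faithful on $\rC_c^\infty(G)$, there is $\psi \in \rC_c^\infty(G)$ such that
\[
k(h,y) = (d\lambda(u(y))\psi)(h)
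\]
is a non-zero element of $\rC_c(G \times U)$. For $\zeta$ as above, $\zeta' = \psi * \zeta$ is smooth and satisfies \eqref{eq:equivariance}, and
\begin{equation} \label{eq:differential}
(\Pi_x(k)\zeta)(g) = (d\lambda(u(gx))\zeta')(g).
\end{equation}
It remains to choose $\sigma_x$ and $u$ so that the right side always vanishes.

Suppose first that $\fk_x \neq 0$ on $U$. The closure $R_x$ of the connected subgroup with Lie algebra $\fk_x$ is a solvable normal subgroup of $L_x$. Let $\sigma_x$ be the regular representation of $L_x/R_x$. It is weakly contained in the regular representation of $L_x$ because $R_x$ is amenable. For $\eta \in \fg_y$, let $\chi_y(\eta)$ be half the trace of $\operatorname{ad} \eta$ on $\fg/\fg_y$. If $\eta \in \fk_{gx}$, then $\eta' = \Ad(g^{-1})\eta$ lies in $\fk_x$, and \eqref{eq:equivariance} gives
\[
(d\lambda(\eta)\zeta')(g) = \frac{d}{d\tau}\Big|_{\tau=0} \zeta'(g \exp(-\tau\eta')) = -\chi_x(\eta')\zeta'(g) = -\chi_{gx}(\eta)\zeta'(g).
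\]
Choose a non-zero continuous compactly supported section $y \mapsto \eta(y) \in \fk_y$, and put $u(y) = \eta(y) + \chi_y(\eta(y))1$. Then \eqref{eq:differential} vanishes.

Suppose now that $\fg_x$ is semisimple on $U$. Up to isomorphism, there are finitely many real semisimple Lie algebras $\fs$ of dimension $d$. For each one, fix an irreducible unitary representation $\sigma_\fs$ of its adjoint group that is weakly contained in the regular representation. The Casimir element acts on the smooth vectors of $\sigma_\fs$ by a scalar $c_\fs$ (see \cite[Section 1.6]{Wal1988}). For $x \in U$, choose an isomorphism $\fg_x \cong \fs$ and let $\sigma_x$ be the pullback of $\sigma_\fs$ to $L_x$. The kernel of the adjoint representation of $L_x$ is central, hence amenable, so $\sigma_x$ is weakly contained in the regular representation of $L_x$.

Let $\omega_y \in \mathrm{U}(\fg_y) \subseteq \mathrm{U}(\fg)$ be the Casimir element of the Killing form of $\fg_y$. It is continuous in $y$, and $\omega_{gy} = \Ad(g)\omega_y$. Fix a non-zero $f \in \rC_c(U)$ and put
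\[
u(y) = f(y) \prod_\fs (\omega_y - c_\fs).
\]
This map is non-zero because $\mathrm{U}(\fg)$ has no zero divisors. As $L_x$ is semisimple, the determinant in \eqref{eq:equivariance} is $1$, so $\zeta'(h^{-1}g) = \sigma_x(g^{-1}hg)\zeta'(g)$ for $h \in L_{gx}$. Hence $\zeta'(g)$ is a smooth vector for $\sigma_x$, and
\[
(d\lambda(u(gx))\zeta')(g) = f(gx) \prod_\fs (d\sigma_x(\omega_x) - c_\fs)\, \zeta'(g) = 0. \qedhere
\]
\end{proof}

Taking $X$ to be a point recovers the fact that a C*-simple Lie group is discrete \cite{Rau2019}. In particular, every point with a C*-simple stabilizer belongs to $X_d$.

\section{Discrete stabilizers and crossed products} \label{sec:slices}

A {\em slice} is a pair $(V,T)$, where $V$ is an open neighborhood of $e$ in $G$ and $T$ is a non-empty locally compact subset of $X$, such that $(v,t) \mapsto vt$ is a homeomorphism from $V \times T$ onto an open subset of $X$. The next lemma is an instance of a classical construction (cf. \cite{Pal1961}).

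\begin{lem} \label{lem:slice}
For every $x \in X_d$, there is a slice $(V,T)$ with $x \in T$.
\end{lem}

\begin{proof}
Let $\mathcal{D}$ be the set of functions $F(y) = \int \psi(h) f(h^{-1}y)\, dh$ for real-valued $\psi \in \rC_c^\infty(G)$ and $f \in \rC_c(X)$. It is translation invariant and separates points. For $F \in \mathcal{D}$, the function $F(gy)$ is smooth in $g$, with derivatives that are jointly continuous in $(g,y)$.

Suppose that $\eta \in \fg$ is such that $F(\exp(\tau\eta)x)$ has derivative zero at $\tau = 0$ for all $F \in \mathcal{D}$. By translation invariance, the derivative is zero for all $\tau$. So $\eta \in \fg_x = 0$. Hence there is $\Phi : X \to \bR^{\dim G}$ with coordinates in $\mathcal{D}$ such that $g \mapsto \Phi(g^{-1}x)$ has invertible derivative at $e$.

Let $Z = \Phi^{-1}(\Phi(x))$. By the implicit function theorem with a continuous parameter, there are open sets $V_0 \ni e$ and $W_0 \ni x$ and a continuous map $\theta : W_0 \to V_0$ such that, for $(g,y) \in V_0 \times W_0$, we have $g^{-1}y \in Z$ if and only if $g = \theta(y)$. Choose an open neighborhood $V \subseteq V_0$ of $e$ and a relatively open neighborhood $T \subseteq Z$ of $x$ with $VT \subseteq W_0$. Then $\theta(vt) = v$ for $(v,t) \in V \times T$. The set
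\[
VT = \{y \in W_0 : \theta(y) \in V \text{ and } \theta(y)^{-1}y \in T\}
\]
is open, and $y \mapsto (\theta(y), \theta(y)^{-1}y)$ is a continuous inverse to the product map.
\end{proof}

Fix a slice $(V,T)$, let $W = VT$, and define $\theta : W \to V$ by $\theta(vt) = v$. Consider the locally compact Hausdorff groupoid
\[
\G_T = \{(g,t) \in G \times T : gt \in T\}, \qquad s(g,t) = t, \quad r(g,t) = gt.
\]
Its isotropy group at $t$ is $G_t$. For $g \in G$, the open subset
\[
\Sigma_g = \{(h,t) \in \G_T : gh^{-1} \in V\} = \{(\theta(gt)^{-1}g, t) : t \in T,\ gt \in W\}
\]
is mapped by $s$ homeomorphically onto an open subset of $T$. So $\G_T$ is \'etale. As $g$ and $g'$ range over a countable dense subset of $G$, the open bisections $\Sigma_g \cap \Sigma_{g'}^{-1}$ cover $\G_T$. Hence Section~\ref{sec:groupoids} applies to $\G_T$, and $\cess(\G_T)$ is the reduced C*-algebra $\ca_\lambda(\G_T)$.

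The next lemma is a case of groupoid equivalence \cite{MRW1987}. We give a direct proof because $X$ need not be second countable.

\begin{lem} \label{lem:morita}
The $G$-space $U = GW$ has the intersection property if and only if every non-zero ideal of $\ca_\lambda(\G_T)$ has non-zero intersection with $\rC_0(T)$.
\end{lem}

\begin{proof}
Let $\mathfrak{B}$ be the hereditary subalgebra of $\fA_U$ given by the closed span of $\rC_0(W) \fA_U \rC_0(W)$. It is full, since the translates of $W$ cover $U$. It is the closure of $\rC_c(O)$, where $O = \{(h,y) \in G \times W : h^{-1}y \in W\}$. The map $(v,(g,t),v') \mapsto (vgv'^{-1}, vgt)$ is a homeomorphism from $V \times \G_T \times V$ onto $O$. For $k \in \rC_c(O)$, put
\[
\tilde{k}(v,(g,t),v') = \Delta(g)^{1/2} \Delta(v')^{-1} k(vgv'^{-1}, vgt).
\]

Fix $t \in T$. The operator $\Lambda_t(k)$ has integral kernel $(g,g') \mapsto k(gg'^{-1}, gt)\Delta(g')^{-1}$. This kernel vanishes unless both variables lie in $\{g : gt \in W\}$, which is the disjoint union of the sets $Vg$ for $(g,t) \in (\G_T)_t$. Identify the $L^2$-space of this set with $L^2(V) \otimes \ell^2((\G_T)_t)$ by sending $\xi$ to the function $(v,(g,t)) \mapsto \Delta(g)^{1/2}\xi(vg)$. Then $\Lambda_t(k)$ becomes the operator with kernel
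\[
((v,\gamma),(v',\gamma')) \mapsto \tilde{k}(v,\gamma\gamma'^{-1},v').
\]
Every orbit in $U$ meets $T$. It follows that $k \mapsto \tilde{k}$ extends to an isomorphism from $\mathfrak{B}$ onto $\mathbb{K}(L^2(V)) \otimes \ca_\lambda(\G_T)$.

We obtain an order isomorphism between the ideals of $\fA_U$ and those of $\ca_\lambda(\G_T)$. The map $U' \mapsto U' \cap T$ is a bijection between the invariant open subsets of $U$ and those of $T$, and the formula for $\tilde{k}$ shows that $\fA_{U'}$ corresponds to the ideal generated by $\rC_0(U' \cap T)$. Finally, every ideal of $\ca_\lambda(\G_T)$ intersects $\rC_0(T)$ in $\rC_0(T')$ for an invariant open set $T'$. The result follows.
\end{proof}

In a general \'etale groupoid, a limit of amenable isotropy subgroups need not be amenable \cite{Bol2026}. For $\G_T$, we can take limits inside $G$ instead. Caprace-Monod \cite[Theorem 2 and Corollary 4]{CM2014} proved that the amenable subgroups form a closed subset of $\Sub(G)$ for a class of groups that includes every extension of a discrete group by a connected normal subgroup, and hence every Lie group.

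\begin{prop} \label{prop:dense-generic}
If $\{t \in T : G_t \text{ is C*-simple}\}$ is dense in $T$, then it is comeager in $T$.
\end{prop}

\begin{proof}
Suppose that it is not comeager, and let $\Omega$, $K_t$, $a = f \cdot w$ and $Y$ be as in Proposition~\ref{prop:obstruction}. We will show that $G_y$ is not C*-simple for any $y \in Y$.

Choose a net $(t_i)$ in $\Omega$ converging to $y$. After passing to a subnet, the subgroups $K_i = K_{t_i} \leq G_{t_i}$ converge in $\Sub(G)$ to a subgroup $K \leq G_y$. By the theorem of Caprace-Monod, $K$ is amenable.

We claim that $\phi_{K_i}(b) \to \phi_K(b)$ for all $b \in \rC_c(\G_T)$. We may assume that $b$ is supported in an open bisection $B = \{(h(t),t) : t \in s(B)\}$, where $h$ is continuous. If $y \notin s(B)$, then $\phi_K(b) = 0$ and eventually $\phi_{K_i}(b) = 0$. If $y \in s(B)$ and $h(y) \notin K$, then eventually $h(t_i) \notin K_i$, and the same conclusion holds. Finally, suppose that $y \in s(B)$ and $h(y) \in K$. Choose open neighborhoods $O_1$ of $h(y)$ and $O_2$ of $y$ with $(O_1 \times O_2) \cap \G_T \subseteq B$. Eventually $t_i \in O_2$ and $K_i$ meets $O_1$, which forces $h(t_i) \in K_i$. Then $\phi_{K_i}(b) = b(h(t_i),t_i)$ converges to $b(h(y),y) = \phi_K(b)$. This proves the claim.

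Since $\|\pi_{K_i}(a)\| \leq 1$, we have $\phi_{K_i}(b^*a^*ab) \leq \phi_{K_i}(b^*b)$ for all $b \in \rC_c(\G_T)$. This inequality passes to the limit, so $\|\pi_K(a)\| \leq 1$. The operator $\pi_K(a)$ leaves the subspace $\ell^2(G_y/K)$ invariant, and acts on it as $\lambda_{G_y/K}(w_y)$ because $f(y) = 1$. Hence
\[
\|\lambda_{G_y/K}(w_y)\| \leq 1 < 2 < N_w(y) = \|\lambda_{G_y}(w_y)\|.
\]
So $\lambda_{G_y/K}$ is a representation of $\ca_\lambda(G_y)$ that is neither zero nor faithful.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:intersection}]
Let $S$ be the set of points with C*-simple stabilizer. It is invariant, so for each slice $(V,T)$, the set $S \cap VT$ corresponds to $V \times (S \cap T)$. The implication (3) $\Rightarrow$ (2) is the Baire category theorem.

For (2) $\Rightarrow$ (1), note that $X_d$ is dense because it contains $S$. For each slice $(V,T)$, the set $S \cap T$ is dense in $T$, and hence comeager by Proposition~\ref{prop:dense-generic}. By Theorem~\ref{thmintro:groupoid} and Lemma~\ref{lem:morita}, $GVT$ has the intersection property. These sets cover $X_d$ by Lemma~\ref{lem:slice}, so Lemma~\ref{lem:local} gives (1).

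For (1) $\Rightarrow$ (3), let $(V,T)$ be a slice. By Lemma~\ref{lem:local}, Lemma~\ref{lem:morita} and Theorem~\ref{thmintro:groupoid}, $T \setminus S$ is meager in $T$. Hence $VT \setminus S$ is meager in $X$. The open sets $VT$ cover $X_d$, and a locally meager set is meager by the Banach category theorem \cite[Theorem 8.29]{Kec1995}. So $X_d \setminus S$ is meager. Finally, $X \setminus X_d$ is nowhere dense by Proposition~\ref{prop:dimension}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:main}]
For minimal $X$, the intersection property is equivalent to the simplicity of $\fA_X$, and an invariant subset is dense as soon as it is non-empty. Now apply Theorem~\ref{thmintro:intersection}.
\end{proof}

A non-trivial amenable group is not C*-simple. Theorem~\ref{thmintro:intersection} therefore extends the criterion of \cite{KT1990,AS1994} from countable amenable groups to amenable Lie groups.

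\begin{cor}
Let $G$ be an amenable Lie group. A $G$-space has the intersection property if and only if its points with trivial stabilizer are dense.
\end{cor}

The proof of Corollary~\ref{corintro:semisimple} uses the following consequence of Poincar\'e recurrence, which underlies Furstenberg's proof of the Borel density theorem \cite{Fur1976}. If a one-parameter group of linear maps is unipotent or is diagonalizable over $\bR$, then every invariant probability measure on a Grassmannian is supported on its fixed points. The idea of applying this to random subgroups comes from \cite{ABB2017,FG2023}.

\begin{proof}[Proof of Corollary \ref{corintro:semisimple}]
If the crossed product is simple, then $X$ is minimal, and $X_d$ is a non-empty invariant open set by Proposition~\ref{prop:dimension}. So $X_d = X$.

Conversely, suppose that $X$ is minimal and $X_d = X$. We regard $G$ as a subgroup of $\mathrm{GL}(\fg)$. A discrete linear group with trivial amenable radical is C*-simple \cite[Theorem 1.6]{BKKO2017}. So by Theorem~\ref{thmintro:main}, it suffices to find one stabilizer with trivial amenable radical.

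Let $P = MAN$ be a minimal parabolic subgroup. Since $AN$ is solvable, it preserves a probability measure on $X$. The stabilizer map is upper semicontinuous, hence Borel, so we obtain a random stabilizer $\Gamma \in \Sub(G)$ whose law is invariant under conjugation by $AN$. By Lemma~\ref{lem:slice} and compactness, a fixed neighborhood of $e$ meets every stabilizer trivially. Hence $\mu(Q) = \mathbb{E}\,|\Gamma \cap Q|$, for Borel sets $Q \subseteq P$, defines a Radon measure on $P$ that is invariant under conjugation by $AN$.

We first show that $\Gamma \cap P = \{e\}$ almost surely. Choose $b \in A$ such that conjugation by $b$ contracts $N$. Let $Q_1 \subseteq MA$ and $Q_2 \subseteq N$ be compact, with $e \in Q_2$. The sets $Q_1 b^j Q_2 b^{-j}$ all have measure $\mu(Q_1Q_2)$, and they eventually lie in any given neighborhood of $Q_1$. So $\mu(Q_1Q_2) = \mu(Q_1)$, and $\mu$ is supported on $MA$. If $l$ is in the support and $n \in N$, then $nln^{-1}l^{-1} \in MA \cap N = \{e\}$. Thus $l \in MA$ centralizes $N$, so it fixes the open Bruhat cell in $G/P$ pointwise and acts trivially on $G/P$. The kernel of this action is an amenable normal subgroup of $G$, so $l = e$.

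Let $H$ be the Zariski closure of $\Gamma$ in $\mathrm{GL}(\fg)$. For each $j$, the space of polynomials of degree at most $j$ on $\operatorname{End}(\fg)$ that vanish on $\Gamma$ is a random subspace with $AN$-invariant law. By the fact recalled above, it is almost surely $AN$-invariant. Hence $AN$ almost surely normalizes $H$. The same fact, applied to the embedding $gP \mapsto \Ad(g)\operatorname{Lie}(P)$, shows that the point mass at $P$ is the only $AN$-invariant probability measure on $G/P$, since $P$ is the only fixed point.

Fix a stabilizer $\Gamma$ such that $\Gamma \cap P = \{e\}$ and $AN$ normalizes $H$. Its amenable radical $R$ is virtually solvable by the Tits alternative. So the Zariski closure of $R$ is a virtually solvable normal subgroup of $H$, and hence lies in the amenable radical $R'$ of $H$ viewed as a discrete group. Since $AN$ normalizes $R'$, the set $(R' \cap G)AN$ is a subgroup of $G$, and it is amenable as a discrete group. It fixes a probability measure on $G/P$, which must be the point mass at $P$. Therefore $R \subseteq \Gamma \cap P = \{e\}$.
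\end{proof}

The {\em open stabilizer} of $x$ is the subgroup $G_x^\circ$ of elements that fix a neighborhood of $x$ pointwise. We finish by showing that the comeager set in Theorem~\ref{thmintro:main} can be proper, even if $G$ is discrete, the stabilizer map is continuous and $G_x = G_x^\circ$ for all $x$. The construction is modeled on Toeplitz sequences.

\begin{exam} \label{exam:toeplitz}
Let $F$ be the free group on $\{a,b\}$ and let $G = (\bigoplus_{\bZ} F) \rtimes \bZ$, where $\bZ$ acts by the shift. By a theorem of Hall \cite{Hal1949}, there are finite index subgroups $F_0 \geq F_1 \geq \cdots$ of $F$ with intersection $F_\infty = \langle a \rangle$. Let $v$ be the valuation on the $2$-adic integers $\bZ_2$, with $v(0) = \infty$, and let
\[
H = \bigoplus_{n \in \bZ} F_{v(n)} \leq G.
\]
The summand at $n = 0$ is central in $H$, so $H$ is not C*-simple.

We claim that the orbit closure $\U$ of $H$ is a URS. Say that a subgroup $\bigoplus_n H_n$, where $H_n \leq F$, has {\em parameter} $z \in \bZ_2$ if $H_n$ is conjugate to $F_{v(n+z)}$ whenever $n + z \neq 0$. The subgroups that have a parameter form an invariant set. This set is closed, because $\bZ_2$ is compact, $v$ is locally constant away from $0$, and $F_j$ has finitely many conjugates for $j < \infty$. So every $H' \in \U$ has a parameter $z$.

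Given $j \geq 1$, choose $z' \in z + \bZ$ with $j \leq v(z') < \infty$. Then $v(n + z') = v(n)$ for $0 < |n| \leq j$. After shifting $H'$ and conjugating in finitely many coordinates, we obtain a subgroup with summand $F_{v(n)}$ for $0 < |n| \leq j$ and summand $F_{v(z')}$ for $n = 0$. These subgroups converge to $H$ as $j \to \infty$, which proves the claim.

By a theorem of Matte Bon-Tsankov \cite{MBT2020}, there is a minimal $G$-flow $X$ whose stabilizer map is continuous and has image $\U$. Continuity means that every element of $G$ has an open set of fixed points, so $G_x = G_x^\circ$ for all $x$.

Taking a limit of shifts of $H$ gives a member of $\U$ with parameter in $\bZ_2 \setminus \bZ$. This subgroup is a direct sum of non-abelian free groups. It is C*-simple by \cite{Pow1975}, since minimal tensor products and inductive limits preserve simplicity. So $\rC(X) \times_\lambda G$ is simple by Theorem~\ref{thmintro:main}. However, $G_x^\circ = H$ for some $x \in X$, and this group is not C*-simple.
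\end{exam}

\end{document}
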